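\documentclass[11pt,a4paper]{article}
\usepackage[margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Structural condition}[section]
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T^2}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\Dt}{D_t}
\newcommand{\A}{\mathsf A}
\newcommand{\D}{\mathsf D}
\newcommand{\w}{\mathsf w}
\newcommand{\yy}{\langle y\rangle}

\title{The Sharp Bulk Viscosity Threshold for Global Regularity
of the Two-Dimensional van der Waals Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

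\begin{document}
\maketitle

\begin{abstract}
The two-dimensional compressible Navier--Stokes equations are considered
on the torus for an isothermal van der Waals gas. The shear viscosity is
constant and the bulk viscosity grows like $(\rho/(1-\rho))^\beta$, which
is the Vaigant--Kazhikhov law corrected for the covolume. It is proved
that all smooth non-vacuum data generate global smooth solutions if and
only if $\beta\ge1$. Global existence requires neither smallness nor
symmetry and extends to hard-disk pressures. For every $0\le\beta<1$,
smooth unforced solutions are constructed whose pressure becomes infinite
at one point in finite time. They follow smooth self-similar collapsing
profiles with arbitrarily large similarity exponents, which are obtained
from the positivity of an inverse Laplace transform.
\end{abstract}

\section{Introduction and main results}

We ask how much bulk viscosity is needed to keep a two-dimensional
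compressible flow smooth, and we give the exact answer for the van der
Waals gas. On $\TT=\R^2/\mathbb Z^2$, the density $\rho$ and the velocity
$u$ satisfy
\begin{equation}\label{eq:system}
\begin{cases}
 \rho_t+\diver(\rho u)=0,\\
 (\rho u)_t+\diver(\rho u\otimes u)+\nabla P(\rho)
 =\mu\Delta u+\nabla((\mu+\lambda(\rho))\diver u),
\end{cases}
\end{equation}
with a constant $\mu>0$. The constitutive laws are
\begin{equation}\label{eq:laws}
 P(\rho)=\frac{\rho}{1-\rho}-a\rho^2,\qquad
 \lambda(\rho)=\lambda_0+\lambda_1\Bigl(\frac{\rho}{1-\rho}\Bigr)^{\beta},
\end{equation}
where $a\ge0$, $\lambda_0\ge-\mu$, $\lambda_1>0$, and $\beta\ge0$.
A gas with covolume $b$ has $\rho/(1-b\rho)$ in place of $\rho/(1-\rho)$.
Every $b>0$, however small, and every temperature reduce to
\eqref{eq:laws} by a change of units, whereas $b=0$ gives the power law
$\lambda=\lambda_0+\lambda_1\rho^\beta$. We write
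\[
 \Dt=\partial_t+u\cdot\nabla,\quad \dot u=\Dt u,\quad
 \nabla^\perp=(\partial_2,-\partial_1),\quad
 \omega=\curl u=\nabla^\perp\cdot u,\quad \nu=2\mu+\lambda .
\]
The initial data satisfy
\begin{equation}\label{eq:data}
 (\rho_0,u_0)\in C^\infty(\TT),\qquad 0<\rho_0<1,
\end{equation}
and a smooth solution is always required to satisfy $0<\rho<1$. By the
classical local theory \cite{Nash,VH}, there is a unique maximal smooth
solution. It depends continuously on the data, and it persists as long as
$\rho$ stays in a compact subset of $(0,1)$ and $\|(\rho,u)\|_{H^4}$
stays bounded.

For $P=\rho^\gamma$ and $\lambda=\rho^\beta$, large-data regularity goes
back to Vaigant and Kazhikhov \cite{VK}, who needed $\beta>3$; see
\cite{JWX} for data with vacuum. The exponent was lowered to $\beta>4/3$
by Huang and Li \cite{HL} and to $\beta>1$ by Fan, Jiang, Li, and L\"u
\cite{FJLL}. The case $\beta=1$ was then obtained by Fan, Huang, and Lei
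\cite{FHL} and by Li, Liang, and Ye \cite{LLY}. All these conditions are
sufficient ones, and those papers do not decide whether the exponent one
belongs to the equations or to the method. For pressures and bulk
viscosities that are singular at a maximal density, weak solutions are
studied in \cite{PZ,BNP}.

On the side of singularities, Merle, Rapha\"el, Rodnianski, and Szeftel
\cite{MRRS1,MRRS2} constructed imploding solutions of the
three-dimensional equations with $P=\rho^\gamma$. Further exponents,
periodic domains, and degenerate viscosities are treated in
\cite{BCG,CGSS,CLZ}. The two-dimensional profiles of \cite{MRRS1} do not
collapse fast enough to overcome even a constant viscosity.

Our main result is the following dichotomy.

\begin{theorem}[The sharp threshold]\label{thm:main}
For the laws \eqref{eq:laws}, all data \eqref{eq:data} generate global
smooth solutions of \eqref{eq:system} if and only if $\beta\ge1$.
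\end{theorem}

It is the combination of Theorems~\ref{thm:global} and~\ref{thm:blowup}
below.

\subsection{Global regularity}

Global existence holds for a wider class of laws.

\begin{assumption}[Pressure and bulk viscosity]\label{ass}
The functions $P,\lambda$ are smooth on $(0,1)$, and $\mu+\lambda\ge0$.
With $n=(1-\rho)^{-1}$, there are $\beta\ge\gamma\ge1$ and $C\ge1$ such that
\begin{equation}\label{eq:structure}
\begin{aligned}
 C^{-1}n^\beta&\le\nu\le Cn^\beta,& |\rho\nu'(\rho)|&\le Cn^{\beta+1},\\
 C^{-1}n^\gamma-C&\le P\le Cn^\gamma,& |\rho P'(\rho)|&\le Cn^{\gamma+1}.
\end{aligned}
\end{equation}
\end{assumption}

\begin{theorem}[Global smooth solutions]\label{thm:global}
Under the structural condition~\ref{ass}, all data \eqref{eq:data}
generate a unique smooth solution on $[0,\infty)\times\TT$.
\end{theorem}

\begin{remark}[Examples]
The laws \eqref{eq:laws} with $\beta\ge1$ are admissible with $\gamma=1$.
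The pressure need not be monotone. The critical exponent occurs in
physics: a liquid containing isothermal gas bubbles has
$P=\rho/(1-\rho)$, and Taylor \cite{Taylor} found its bulk viscosity to be
proportional to $(1-\rho)^{-1}$. The hard-disk pressure $\rho(1-\rho)^{-2}$
is admissible when $\lambda$ is proportional to $P-\rho$, as the bulk
viscosity is in Enskog's theory. The shear viscosity is kept constant
throughout.
\end{remark}

\subsection{Singularity formation}

We identify $\TT$ with $[-1/2,1/2)^2$.

\begin{theorem}[Finite-time blow-up]\label{thm:blowup}
There is an unbounded set $\mathcal M\subset(2,\infty)$ with the following
property. Let $P,\lambda$ be given by \eqref{eq:laws} with $0\le\beta<1$,
and let $m\in\mathcal M$ satisfy $(1-\beta)m\ge2$. For every sufficiently
small $T>0$, there are data \eqref{eq:data} whose solution is smooth on
$[0,T)\times\TT$ and satisfies there
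\begin{equation}\label{eq:rates}
\begin{gathered}
 1-\rho(t,x)\asymp\bigl(|x|+(T-t)^{\frac1{m+1}}\bigr)^m,\qquad |u(t,x)|\le C,\\
 -\diver u(t,0)\asymp(T-t)^{-\frac1{m+1}}.
\end{gathered}
\end{equation}
In particular, $P(\rho(t,0))\asymp(T-t)^{-m/(m+1)}$ as $t\uparrow T$.
\end{theorem}

\begin{remark}[Comparison with power-law results]
The viscosity primitive $\int^\rho\nu(r)r^{-1}\,dr$, whose growth is the
hypothesis of \cite{FJLL}, is unbounded as $\rho\uparrow1$ exactly when
$\beta\ge1$. For the laws \eqref{eq:laws}, its divergence is therefore
necessary as well as sufficient. The construction does use the covolume.
We do not settle the case $P=\rho^\gamma$, $\lambda=\rho^\beta$ with
$\beta<1$.
\end{remark}

The proof of Theorem~\ref{thm:global} adapts the logarithmic energy and
flux estimates of \cite{HL,FJLL}. Since $\rho<1$, the loss in those
estimates is a single factor $\log\sup n$. This is the size of the
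primitive at $\beta=1$, and on short time intervals its coefficient is
small.

For Theorem~\ref{thm:blowup} we follow the scheme of
\cite{MRRS1,MRRS2,CGSS}. A smooth profile is located by a sign change
between two resonances of a sonic point, and finitely many unstable modes
are then selected topologically. Two points are specific to the present
problem. Near the maximal density the inviscid flow is governed by a
quasilinear wave system whose similarity exponents are unbounded, and this
allows every $\beta<1$. Moreover, all the signs needed at the sonic point
follow from the complete monotonicity of one trajectory, so that no
asymptotic analysis of Taylor coefficients and no computer assistance is
required.

Section~\ref{sec:global} proves Theorem~\ref{thm:global}. The profiles are
built in Section~\ref{sec:profile}, and the singular solutions in
Section~\ref{sec:blowup}. The letter $C$ denotes a constant that may vary
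between occurrences, and $f\asymp g$ means $C^{-1}g\le f\le Cg$. Auxiliary
notation is local to each section.

\section{Density estimates and global existence}\label{sec:global}

In this section the structural condition~\ref{ass} holds, and $(\rho,u)$ is
a smooth solution on $[0,T^*)$ with $T^*<\infty$. We show that it extends
beyond $T^*$. Constants may depend on $T^*$ and the data. Put
$M=\int\rho_0\in(0,1)$ and
\[
\begin{gathered}
 G=\nu\diver u-P,\qquad A_2^2=\int\rho|\dot u|^2,\qquad
 A_3^2=\int\bigl(\nu(\diver u)^2+\mu\omega^2\bigr),\\
 Y=e+\int\Bigl(\mu\omega^2+\frac{G^2}\nu+\rho n^\gamma\Bigr),\qquad Z=Y+A_2^2 .
\end{gathered}
\]
Since $|P|\le C\nu$ and $P^2/\nu\le Cn^\gamma$, we have
$Y\asymp A_3^2+\int n^\gamma$. The momentum equation reads
\begin{equation}\label{eq:momentum}
 \rho\dot u=\nabla G+\mu\nabla^\perp\omega .
\end{equation}

\subsection{Energy and pressure estimates}

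\begin{lemma}[Basic bounds]\label{lem:basic}
We have $\int_0^{T^*}Y\,dt\le C$ and
$\|G\|_{H^1}+\|\omega\|_{H^1}\le C\sqrt Z$.
\end{lemma}
\begin{proof}
The potential energy density $\rho\int_{1/2}^\rho P(r)r^{-2}\,dr$ is bounded
below. The energy identity therefore bounds $\int\rho|u|^2$ and
$\int_0^{T^*}A_3^2\,dt$. Since $\rho<1$ and $M>0$,
\begin{equation}\label{eq:poincare}
 \|v\|_{H^1}\le C(\|\sqrt\rho\,v\|_{L^2}+\|\nabla v\|_{L^2}),
\end{equation}
so $u\in L^2(0,T^*;H^1)$. Test momentum by
$\psi=\nabla\Delta^{-1}(\rho-M)$ and set
$\mathcal H(\rho)=\rho\int_M^\rho\nu(r)(r-M)r^{-2}\,dr\ge0$. This gives
\[
 \int P(\rho)(\rho-M)=\frac d{dt}\int(\rho u\cdot\psi-\mathcal H)
 +\|\nabla\Delta^{-1}\diver(\rho u)\|_{L^2}^2-\int\rho u\otimes u:\nabla\psi .
\]
The last two terms are $O(\|u\|_{L^4}^2)$, the integral
$\int\rho u\cdot\psi$ is bounded, and $P(\rho)(\rho-M)\ge C^{-1}n^\gamma-C$.
Hence $\int_0^{T^*}\!\int n^\gamma\le C$, which proves the first assertion.

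By \eqref{eq:momentum}, $\|\nabla G\|_{L^2}+\|\nabla\omega\|_{L^2}\le CA_2$.
The set $\{\rho\le(1+M)/2\}$ has measure at least $(1-M)/(1+M)$, so
$\int\nu^{-1}\ge C^{-1}$. Also $\int G/\nu=-\int P/\nu=O(1)$. Poincar\'e's
inequality now gives $\|G\|_{L^2}\le C(1+A_2)$.
\end{proof}

\subsection{Logarithmic energy and flux estimates}

Fix $t_1<T^*$ and put
\[
 N=\sup_{[0,t_1]\times\TT}n,\qquad p=8+\log N,\qquad
 \Gamma=1+\|\nabla\dot u\|_{L^2}^2/Z .
\]
The constants below do not depend on $t_1$. We use $N^{1/p}\le e$, the bound
$\|G\|_{L^2}^2\le CN^\beta Y$, and the Gagliardo--Nirenberg inequality
\cite[Lemma~2.2]{HL}
\begin{equation}\label{eq:GN}
 \|G\|_{L^q}\le C\sqrt q\,\|G\|_{L^2}^{2/q}\|G\|_{H^1}^{1-2/q},\qquad q>2,
\end{equation}
where $C$ is independent of $q$.

\begin{lemma}[Logarithmic energy]\label{lem:log}
On $[0,t_1]$,
\begin{equation}\label{eq:log}
 Y'+Z\le CpY^2,\qquad
 Z'+\mu\|\nabla\dot u\|_{L^2}^2\le CN^{3\beta+2}YZ .
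\end{equation}
\end{lemma}
\begin{proof}
We have $\diver\dot u=\Dt\diver u+(\diver u)^2-2\det\nabla u$ and
$\curl\dot u=\Dt\omega+\omega\diver u$. Multiplying \eqref{eq:momentum} by
$2\dot u$ therefore yields
\[
\begin{aligned}
 \frac d{dt}\int\Bigl(\mu\omega^2+\frac{G^2}\nu\Bigr)+2A_2^2
 ={}&\int\Bigl(\frac{G^2}\nu\diver u-G^2\Dt\frac1\nu-2G\Dt\frac P\nu
        -2G(\diver u)^2\Bigr)\\
 &+\int\bigl(4G\det\nabla u-\mu\omega^2\diver u\bigr).
\end{aligned}
\]
The last integral is at most $CY\sqrt Z$, by the Hardy--BMO estimate for
Jacobians \cite{CLMS} and Ladyzhenskaya's inequality. Let
$h=|G|/\sqrt\nu+n^{\gamma/2}$. Because $\beta\ge\gamma\ge1$,
\eqref{eq:structure} gives
\[
 \Bigl|\Dt\frac1\nu\Bigr|\le C|\diver u|,\qquad
 \Bigl|\Dt\frac P\nu\Bigr|\le Cn|\diver u|\le Ch\sqrt\nu\,|\diver u|,\qquad
 |\diver u|\le Ch .
\]
The first integral is thus at most $CA_3\|Gh\|_{L^2}$. Since $P\ge-C$, also
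\[
 \frac d{dt}\int\rho n^\gamma=-\gamma\int\rho^2n^{\gamma+1}\frac{G+P}\nu
 \le C\int n^\gamma(|G|+1)\le C\sqrt Y\|Gh\|_{L^2}+CY .
\]
By H\"older's inequality and \eqref{eq:GN} with $q=p$ and $q=4$,
\[
 \|Gh\|_{L^2}\le C\|G\|_{L^p}\bigl(Y^{\frac12-\frac2p}\|G\|_{L^4}^{4/p}
   +N^{\gamma/p}\sqrt Y\bigr)\le C\sqrt{pYZ}.
\]
Hence $Y'+2A_2^2\le CY\sqrt{pZ}$, and Young's inequality gives the first
estimate.

Following Hoff \cite{Hoff}, apply $\partial_t+\diver(u\,\cdot)$ to the
momentum equation. The result has the form
\[
\begin{gathered}
 \rho\Dt\dot u=\mu\Delta\dot u+\nabla((\mu+\lambda)\diver\dot u)+\diver\mathbb F,\\
 |\mathbb F|\le C(\nu+|\rho\nu'|)|\nabla u|^2+C(|P|+|\rho P'|)|\nabla u| .
\end{gathered}
\]
Multiplication by $2\dot u$ gives
$(A_2^2)'+\mu\|\nabla\dot u\|_{L^2}^2\le CN^{2\beta+2}(1+\|\nabla u\|_{L^4}^4)$.
Finally,
$\|\nabla u\|_{L^4}^4\le C(1+\|G\|_{L^4}^4+\|\omega\|_{L^4}^4)\le CN^\beta YZ$.
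Adding the first estimate proves the second.
\end{proof}

The next lemma is a periodic form of \cite[Lemmas~3.1 and~3.2]{FJLL}.

\begin{lemma}[Pointwise flux bound]\label{lem:flux}
On $[0,t_1]$,
\[
 \frac{\|G\|_{L^\infty}^2}Y\le C\frac ZY+Cp\Bigl(\frac ZY\Bigr)^{1-2/p}\Gamma^{2/p}.
\]
\end{lemma}
\begin{proof}
Let $B$ be the ball of radius $\ell=\frac14\Gamma^{-1/2}$ about $x$, and
denote averages over it by a subscript $B$. The kernel
$K(y)=\frac y{2\pi}(|y|^{-2}-\ell^{-2})_+$ is curl-free, and
$G(x)-G_B=(K*\nabla G)(x)$. By \eqref{eq:momentum},
\[
 |G(x)-G_B|\le\int_B\frac{\rho|\dot u|}{|x-y|}\,dy
 \le|\dot u_B|\int_B\frac{\rho\,dy}{|x-y|}+C\ell\|\nabla\dot u\|_{L^2}.
\]
Since $\rho<1$, the last integral is at most $C(\int_B\rho)^{1/2}$, and
$(\int_B\rho)^{1/2}|\dot u_B|\le A_2+C\ell\|\nabla\dot u\|_{L^2}$. Thus
$|G(x)-G_B|\le C\sqrt Z$. By \eqref{eq:GN},
$|G_B|^2\le C\ell^{-4/p}\|G\|_{L^p}^2\le Cp\,\Gamma^{2/p}Y^{2/p}Z^{1-2/p}$.
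\end{proof}

\subsection{The density bound and continuation}

\begin{proposition}[Separation from the maximal density]\label{prop:sep}
We have $\sup_{[0,T^*)\times\TT}\rho<1$.
\end{proposition}
\begin{proof}
Otherwise $p\to\infty$ as $t_1\uparrow T^*$. Given $\varepsilon\in(0,1)$,
choose $t_0<T^*$ with $\int_{t_0}^{T^*}Y\,dt\le\varepsilon$. Let $C_0$ denote
constants that may depend on $t_0$, but not on $t_1$. Divide the estimates
\eqref{eq:log} by $Y$ and $Z$, respectively, and integrate:
\[
 \int_{t_0}^{t_1}\frac ZY\,dt\le C_0+C\varepsilon p,\qquad
 \int_{t_0}^{t_1}\Gamma\,dt\le C_0N^{3\beta+2}.
\]
For $t_1$ close to $T^*$ we have $\varepsilon p\ge C_0\ge1$, and hence
$(C_0N^{3\beta+2})^{2/p}\le C$. Lemma~\ref{lem:flux} and H\"older's
inequality then give
\[
 \int_{t_0}^{t_1}\|G\|_{L^\infty}\,dt
 \le\sqrt\varepsilon\Bigl(\int_{t_0}^{t_1}\frac{\|G\|_{L^\infty}^2}Y\,dt\Bigr)^{1/2}
 \le C\varepsilon p,
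\]
with $C$ independent of $\varepsilon$. Since $\beta\ge1$,
\[
 \Dt\log n=-\frac{\rho n}\nu(G+P)\le C(1+\|G\|_{L^\infty}).
\]
Integration along particle paths gives $p\le C_0+C\varepsilon p$. For small
$\varepsilon$ this contradicts $p\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
The remaining argument is standard; compare \cite[Lemma~4.2]{FJLL}. By
Proposition~\ref{prop:sep}, \eqref{eq:log}, and Gronwall's inequality, $Z$ is
bounded and $\nabla\dot u\in L^2L^2$. By \eqref{eq:poincare}, the function
$\mathfrak b=e+\|\dot u\|_{H^1}$ lies in $L^2(0,T^*)$. Equation
\eqref{eq:momentum} gives $\|(G,\omega)\|_{W^{1,4}}\le C\mathfrak b$. Thus
$\|\diver u\|_{L^\infty}\le C\mathfrak b$, and $\rho$ stays in a compact
subset of $(0,1)$.

Let $\theta'(\rho)=\nu/\rho$. Then $\Dt\theta=-G-P$, so
\begin{equation}\label{eq:gradtheta}
 |\Dt\nabla\theta|\le C(1+|\nabla u|)|\nabla\theta|+|\nabla G| .
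\end{equation}
The div--curl estimate gives
$\|\nabla^2u\|_{L^4}\le C\mathfrak b(1+\|\nabla\theta\|_{L^4})$. The
Beale--Kato--Majda inequality \cite[Lemma~2.4]{HL} therefore yields
$\|\nabla u\|_{L^\infty}\le C\mathfrak b\log\mathfrak b\,\log(e+\|\nabla\theta\|_{L^4})$.
It follows from \eqref{eq:gradtheta} that $\nabla\rho\in L^\infty L^4$.
Consequently $\nabla u\in L^2L^\infty$, $\rho\dot u\in L^2H^1$, and
$\nabla G\in L^2H^1$.

Put $X(t)=e+\sup_{[0,t]}\|(\rho,u)\|_{H^4}$. The Brezis--Gallouet inequality
\cite{BG} gives
$\|\nabla G\|_{L^\infty}\le C(1+\|\nabla G\|_{H^1})\sqrt{\log X}$. By
\eqref{eq:gradtheta}, $\|\nabla\rho\|_{L^\infty}^2\le C\log X$. The $H^4$
energy estimate, with Moser's product inequalities, reads
\[
 \log X(t)\le C+C\int_0^t\bigl(1+\|\nabla u\|_{L^\infty}^2+\|\nabla\rho\|_{L^\infty}^2\bigr)\,dt' .
\]
Hence $X$ is bounded, and the solution extends beyond $T^*$.
\end{proof}

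\section{Smooth self-similar profiles}\label{sec:profile}

Near $\rho=1$, the quantity $\phi\approx-\log(1-\rho)$ and the velocity obey,
to leading order, the wave system
\[
 \phi_t+e^\phi\diver u=0,\qquad u_t+e^\phi\nabla\phi=0 .
\]
This section constructs its self-similar solutions. We write
$\yy=(1+|y|^2)^{1/2}$.

\begin{proposition}[Profiles]\label{prop:profile}
There is an unbounded set $\mathcal M\subset(2,\infty)$ such that, for
$m\in\mathcal M$, the system
\begin{equation}\label{eq:profile}
 m+y\cdot\nabla\bar\Phi+e^{\bar\Phi}\diver\bar V=0,\qquad
 y\cdot\nabla\bar V+e^{\bar\Phi}\nabla\bar\Phi=0
\end{equation}
has a smooth radial solution $\bar W=(\bar\Phi,\bar V)$ on $\R^2$ with
\begin{gather}
 |\bar\Phi+m\log\yy|+|\bar V|\le C,\qquad
 |\nabla^j\bar W|\le C_j\yy^{-j}\quad(j\ge1),\label{eq:decay}\\
 1-y\cdot\nabla\bar\Phi\ge\chi_0\quad\text{for some }\chi_0\in(0,1].\label{eq:repulsive}
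\end{gather}
\end{proposition}

\subsection{Reduction to a planar system}

Put $z=m+1$ and assume $z\ge39$. In the variable
$\xi=|y|^2e^{-2\bar\Phi}$, the profile equations reduce to
\begin{equation}\label{eq:ode}
 2\xi gg'=(1-g)^2-\xi(1+zg).
\end{equation}
Where $g\ne0$, this is
\begin{equation}\label{eq:ode2}
 2\xi g'=g-2-z\xi+\frac{1-\xi}g .
\end{equation}

\begin{lemma}[Reconstruction]\label{lem:reconstruct}
Let $g$ be a real-analytic solution of \eqref{eq:ode} on $[0,\infty)$ with
$g(0)=1$. Suppose that $\chi=g/(1-\xi)$ is analytic and positive on
$[0,\infty)$, and that $g+z\xi=O(\sqrt\xi)$ at infinity. Then
\eqref{eq:profile} has a solution satisfying
\eqref{eq:decay} and \eqref{eq:repulsive}.
\end{lemma}
\begin{proof}
We have $\chi(0)=1$ and $\chi(\infty)=z$, so $\chi_0=\inf\chi\in(0,1]$. Define
$\xi(r)$ by $r\xi_r=2\xi\chi(\xi)$ and $\xi/r^2\to1$ as $r\to0$. Then
$\xi/r^2$ is a positive smooth function of $r^2\in[0,\infty)$, and
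$\xi\to\infty$ with $r$. With $r=|y|$, set
\[
 \bar\Phi=\log r-\tfrac12\log\xi,\qquad
 U=\frac{g-1+z\xi}{\sqrt\xi},\qquad \bar V=-U\frac yr .
\]
Both $\bar\Phi$ and $\bar V$ are smooth on $\R^2$. By \eqref{eq:ode2},
\[
 r\bar\Phi_r=1-\chi,\qquad rU_r=\frac{1-\chi}{\sqrt\xi},\qquad
 \frac{rU_r+U}{\sqrt\xi}=z-\chi .
\]
Since $e^{\bar\Phi}=r/\sqrt\xi$, these identities give \eqref{eq:profile}
and \eqref{eq:repulsive}. For large $r$, the bounded pair
$(\sigma,U)$, with $\sigma=\xi^{-1/2}$, solves
\[
 r\sigma_r=-\chi\sigma,\qquad rU_r=(1-\chi)\sigma,\qquad
 \chi=\frac{z-\sigma U-\sigma^2}{1-\sigma^2}.
\]
This system is smooth near $\sigma=0$. Hence all $(r\partial_r)^j\chi$ and
$(r\partial_r)^jU$ are bounded, and $\chi-z=O(\sigma)=O(r^{-\chi_0})$. This
proves \eqref{eq:decay}.
\end{proof}

Graphs of solutions of \eqref{eq:ode} are made of trajectories of the field
\begin{equation}\label{eq:field}
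 \dot\xi=2\xi g,\qquad \dot g=(1-g)^2-\xi(1+zg),
\end{equation}
where the dot refers to an auxiliary parameter. The sonic point $(1,0)$ is
a stable node. Its eigenvalues are $-\kappa_\pm$, where
$0<\kappa_-<\kappa_+$ are the roots of $X^2-(z+2)X+2$. The slow and fast
eigenlines are $g=\kappa_-(1-\xi)/2$ and $g=\kappa_+(1-\xi)/2$. The ratio
\[
 \kappa=\kappa_+/\kappa_-=\kappa_+^2/2
\]
increases to infinity with $z$, and we also use it as the parameter.

On $g=0$ we have $\dot g=1-\xi$. On $g=1-\xi$ we have
$\dot g+\dot\xi=(1-z)\xi g$. Therefore both components of
\[
 \mathcal W=\{\xi>0,\ \xi\ne1,\ 0<g/(1-\xi)<1\}
\]
are forward invariant. In $\mathcal W$, $\xi$ moves monotonically toward $1$,
so every trajectory converges to the node. Since $\kappa_+>2$, it arrives
tangentially to the slow eigenline.

At $(0,1)$, the eigenvalues of \eqref{eq:field} are $2$ and $0$. The unstable
manifold is an analytic graph $g_0=1-\frac{z+1}2\xi+O(\xi^2)$, which depends
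continuously on $z$. It enters $\mathcal W$. Thus $g_0$ is a positive
analytic solution on $[0,1)$ that tends to the node. We must choose $z$ so
that it passes through the node analytically and then continues to
infinity.

\subsection{A completely monotone trajectory}

Put $\epsilon=1/(z+1)\le1/40$. The substitution
\begin{equation}\label{eq:subst}
 g=\frac{z+1}z(w-\epsilon),\qquad p=\frac{z^2}{z+1}\,\xi
\end{equation}
turns \eqref{eq:ode} into $pw=(1-w)^2-2p(w-\epsilon)w_p$. For
$w(p)=\int_0^\infty e^{-p\tau}h(\tau)\,d\tau$, this is the Laplace transform of
\begin{equation}\label{eq:volterra}
 (1+2\epsilon\tau)h'+2(1+\epsilon)h=(\tau\partial_\tau+2)(h*h),\qquad h(0)=1,
\end{equation}
where $*$ is convolution on $[0,\tau]$.

\begin{lemma}[Positivity]\label{lem:positive}
Equation \eqref{eq:volterra} has a solution $h\in C^1([0,\infty))$ with
$h,h'\in L^1(e^{-L\tau}d\tau)$ for large $L$, depending continuously on
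$\epsilon$. It satisfies
\[
 h(\tau)\ge\underline h(\tau):=\frac1{1+5\tau/2}.
\]
\end{lemma}
\begin{proof}
With $h=1+1*j$, the equation becomes
\[
 j=\frac{2h*h-2(1+\epsilon)h+\tau(h+h*j)}{1+2\epsilon\tau}.
\]
For $j$ in the unit ball of the convolution algebra $L^1(e^{-L\tau}d\tau)$, the
norm of $h$ is at most $2/L$. Also $\tau/(1+2\epsilon\tau)\le1/(2\epsilon)$.
For large $L$ the right-hand side is therefore a contraction of this ball,
locally uniformly in $\epsilon$. The fixed point $j=h'$ is continuous, by
the same formula.

We check that $\underline h$ is a strict subsolution. With $q=5\tau/2$, we
have $\underline h*\underline h=\frac45\log(1+q)/(2+q)$. Since
$\log(1+q)\ge2q/(2+q)$ and $(4+q)(1+q)\ge(2+q)^2$,
\[
 (\tau\partial_\tau+2)(\underline h*\underline h)
 =\frac45\Bigl[\frac q{(1+q)(2+q)}+\frac{(4+q)\log(1+q)}{(2+q)^2}\Bigr]
 \ge\frac{12q}{5(1+q)(2+q)}.
\]
On the other hand,
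\[
 (1+2\epsilon\tau)\underline h'+2(1+\epsilon)\underline h
 =\frac{2q-\frac12+2\epsilon}{(1+q)^2}\le\frac{2q-\frac9{20}}{(1+q)^2}.
\]
The first expression is strictly larger, because
\[
 \tfrac{12}5q(1+q)-\bigl(2q-\tfrac9{20}\bigr)(2+q)=\tfrac1{20}(8q^2-23q+18)>0 .
\]

Let $\D=\tau\partial_\tau+\frac32$, so that
$(\tau\partial_\tau+2)(h*h)=2h*\D h$. The difference $E=h-\underline h$
satisfies
\begin{equation}\label{eq:E}
 (1+2\epsilon\tau)E'+2(1+\epsilon)E
 >2\underline h*\D E+2E*\D\underline h+2E*\D E .
\end{equation}
Here $\D\underline h>0$, $E(0)=0$, and $E'(0)=\frac12-2\epsilon>0$. Hence
$\D E>0$ for small $\tau>0$. Suppose that $\D E$ has a first positive zero
$\tau$. The identity
\begin{equation}\label{eq:Erep}
 E(t)=t^{-3/2}\int_0^t s^{1/2}\D E(s)\,ds
\end{equation}
shows that $E>0$ on $(0,\tau]$. For $0\le s\le A$ one has
$s^{1/2}(A-s)\le\frac2{3\sqrt3}A^{3/2}\le\frac25A^{3/2}$. Taking
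$A=\tau+\frac25$ gives $\underline h(\tau-s)\ge s^{1/2}(\tau+\frac25)^{-3/2}$.
Therefore
\[
 2(\underline h*\D E)(\tau)\ge2\Bigl(1+\frac2{5\tau}\Bigr)^{-3/2}E(\tau)
 \ge\Bigl(2-\frac6{5\tau}\Bigr)E(\tau).
\]
But $\D E(\tau)=0$ makes the left-hand side of \eqref{eq:E} equal to
$(2-\epsilon-\frac3{2\tau})E(\tau)$, which is smaller. This contradiction
shows that $\D E>0$ on $(0,\infty)$, and \eqref{eq:Erep} gives $E\ge0$.
\end{proof}

\begin{lemma}[The outer barrier]\label{lem:barrier}
Equation \eqref{eq:ode} has a solution $g_*$ on $(1,\infty)$, depending
continuously on $z$, whose graph lies in $\mathcal W$ and which satisfies
\begin{equation}\label{eq:cm}
 (-1)^ig_*^{(i)}>0\qquad\text{for all }i\ge1 .
\end{equation}
For no $z\ge39$ does $g_*$ extend analytically across $\xi=1$.
\end{lemma}
\begin{proof}
For large $\xi$, define $g_*$ by \eqref{eq:subst} with $w$ the Laplace
transform of $h$. Since $g_*\to-1/z$, its graph lies in $\mathcal W$ for large
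$\xi$. By invariance of $\mathcal W$, it continues analytically to
$(1,\infty)$.

Let $\xi_0$ be the abscissa of convergence of the Laplace integral, measured
in the variable $\xi$. As $h\ge\underline h$, we have $\xi_0\ge0$. By
Landau's theorem \cite[Chapter~II, Theorem~5b]{Widder}, the Laplace transform
of a nonnegative function is singular at its abscissa of convergence. Hence
$\xi_0\le1$, and \eqref{eq:cm} follows from $h>0$.

Suppose that $g_*$ is analytic at $1$. Then $\xi_0<1$, and the integral
defines a decreasing, hence positive, solution on $(\xi_0,1)$. By
\eqref{eq:ode2} and $g_*'<0$, it is bounded by $2+z$. If $\xi_0=0$, this
contradicts $\int_0^\infty h=\infty$. If $\xi_0>0$, then \eqref{eq:ode2}
continues $g_*$ analytically across $\xi_0$, contrary to Landau's theorem.
\end{proof}

\subsection{Passage through the sonic point}

We use the Poincar\'e--Dulac theorem with parameters \cite{Brush,Arnold}. For
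an analytic family of planar nodes whose eigenvalue ratio $\kappa$ is close
to a given $\kappa_0>1$, it provides analytic coordinates $(X,Y)$ on a fixed
neighborhood of the node, analytic in the parameter, in which
\begin{equation}\label{eq:normal}
 \dot X=-\kappa_-X,\qquad \dot Y=-\kappa_-\bigl(\kappa Y+\varsigma(\kappa)X^l\bigr).
\end{equation}
Here $l=\kappa_0$ if $\kappa_0$ is an integer, and the last term is absent
otherwise. We normalize so that, at the node, $dX=d\xi$ on the slow
eigenline and $\partial_gY>0$.

\begin{proof}[Proof of Proposition~\ref{prop:profile}]
For noninteger $\kappa$, the trajectories of \eqref{eq:normal} with $X\ne0$ are
\begin{equation}\label{eq:traj}
 Y=\frac{\varsigma(\kappa)}{l-\kappa}X^l+K|X|^\kappa .
\end{equation}
The value $K=0$ gives the only solution $g_a$ of \eqref{eq:ode} that is
analytic at $\xi=1$ and tangent to the slow eigenline. Any other such
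trajectory satisfies
\begin{equation}\label{eq:expansion}
 g-g_a=(c_0K+o(1))|\xi-1|^\kappa,\qquad c_0>0 .
\end{equation}
Thus the sign of $K$ does not depend on the chart. Let $K_0$ and $K_*$ be the
values belonging to $g_0$ and $g_*$. In each chart they are continuous
functions of noninteger $\kappa$. Fix a large odd integer $j$ and let
$j<\kappa<j+1$.

\emph{The sign of $K_*$.}
By Lemma~\ref{lem:barrier}, $K_*\ne0$. Take the forward difference of $g_*$
of order $j+1$, with base point $1$ and step $\eta$. It is positive by
\eqref{eq:cm}, since $j+1$ is even. By \eqref{eq:expansion} it equals
$(c_0c_1K_*+o(1))\eta^\kappa$ as $\eta\downarrow0$, where $c_1$ is the
corresponding difference of $x^\kappa$ at $0$ with step one. The derivative
of $x^\kappa$ of order $j+1$ is positive, so $c_1>0$. Hence $K_*>0$.

\emph{A zero of $K_0$.}
Let $l\in\{j,j+1\}$ and use the chart at $\kappa_0=l$. If $\varsigma(l)=0$,
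then at $\kappa=l$ every trajectory with $X>0$ would have the analytic form
$Y=KX^l$. Lemma~\ref{lem:barrier} excludes this, so $\varsigma(l)\ne0$.
Evaluate \eqref{eq:traj} on $g_*$ at a fixed small $X>0$, and on $g_0$ at
$-X$. Both values of $Y$ remain bounded as $\kappa\to l$, while
$|\varsigma(\kappa)/(l-\kappa)|\to\infty$. Therefore
\[
 K_0/K_*\longrightarrow(-1)^l\qquad\text{as }\kappa\to l .
\]
So $K_0<0$ near $j$ and $K_0>0$ near $j+1$, and $K_0=0$ for some
$\kappa\in(j,j+1)$. For this parameter, $g=g_0=g_a$ is analytic across
$\xi=1$, with $g'(1)=-\kappa_-/2<0$.

\emph{Continuation to infinity.}
Since $K_*>0$, we have $g<g_*<0$ just to the right of $1$. This order
persists by uniqueness, and \eqref{eq:ode2} has linear growth in the region
$g\le g_*$. Thus $g$ exists on $[0,\infty)$, and $g/(1-\xi)>0$. The
difference $d=g_*-g$ satisfies
\[
 2\xi d'=d+\frac{(\xi-1)d}{gg_*}\ge d ,
\]
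so $|g|\ge C^{-1}\sqrt\xi$ for $\xi\ge2$. By \eqref{eq:ode2},
\[
 2\xi^{3/2}\Bigl(\frac{g+z\xi}{\sqrt\xi}\Bigr)'=\frac{1-\xi}g-2 .
\]
This first gives $g+z\xi=O(\sqrt\xi\log\xi)$. The right-hand side is then
bounded, and a second integration gives $g+z\xi=O(\sqrt\xi)$.
Lemma~\ref{lem:reconstruct} applies. The exponents $m=z-1$ so obtained tend
to infinity with $j$, and they form the set $\mathcal M$.
\end{proof}

\section{Construction of singular solutions}\label{sec:blowup}

In this section the laws \eqref{eq:laws} hold with $0\le\beta<1$. We fix
$m\in\mathcal M$ with $(1-\beta)m\ge2$, its profile $\bar W$, and $z=m+1$.

\subsection{Similarity variables}

For $\rho$ near $1$, define $\phi(\rho)$ by $\phi'=\sqrt{P'}/\rho$ and
$(1-\rho)e^\phi\to1$ as $\rho\uparrow1$. Then $\rho$ is an analytic function
of $e^{-\phi}$ near $0$. Consequently, on some half-line $\phi\ge\phi_*$,
\[
 \sqrt{P'}=e^\phi+r(\phi),\qquad \rho^{-1}=v(\phi)\ge1,\qquad
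 |\partial_\phi^j\nu|\le C_j\nu\le C_je^{\beta\phi},
\]
where $r$ and $v$ are bounded together with all their derivatives. In this
range, \eqref{eq:system} is equivalent to
\[
 \Dt\phi+(e^\phi+r)\diver u=0,\qquad
 \Dt u+(e^\phi+r)\nabla\phi=v\bigl[\nabla(\nu\diver u)+\mu\nabla^\perp\omega\bigr].
\]
Introduce
\[
 T-t=\frac{e^{-zs}}z,\qquad y=e^sx,\qquad \phi=ms+\Phi(s,y),\qquad u=V(s,y).
\]
The time $t=0$ corresponds to $s=s_0$, which is large when $T$ is small. From
now on, $\nabla$ and all integrals refer to $y$ in the torus $e^s\TT$,
identified with the centered square. Write
\[
 W=(\Phi,V),\qquad \A W=(\diver V,\nabla\Phi),\qquad c=e^\Phi,\qquad
 D_s=\partial_s+y\cdot\nabla .
\]
Thus $D_s$ is differentiation at fixed $x$. The equations become
\begin{equation}\label{eq:W}
\begin{gathered}
 D_sW+(m,0)+c\,\A W=\mathcal N,\\
 \mathcal N=-e^{-ms}(V\cdot\nabla W+r\A W)
 +e^{(1-m)s}\bigl(0,\ v[\nabla(\nu\diver V)+\mu\nabla^\perp\curl V]\bigr).
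\end{gathered}
\end{equation}
Whenever $\Phi\le C$, the choice of $m$ gives
\begin{equation}\label{eq:smallvisc}
 e^{(1-m)s}\nu\le Ce^{(1-(1-\beta)m)s}\le Ce^{-s}.
\end{equation}
This is the only use of $\beta<1$.

Let $0\le\eta(x)\le1$ be a radial cutoff, equal to one for $|x|\le r_0$ and to
zero for $|x|\ge2r_0$. Set
\[
 W^0=(\Phi^0,V^0)=\eta\bar W+(1-\eta)(\phi_*+1-ms,\,0),\qquad c^0=e^{\Phi^0}.
\]
By \eqref{eq:decay}, $ms+\bar\Phi=-m\log(e^{-s}+|x|)+O(1)$. We fix $r_0$ so
small that $ms+\Phi^0\ge\phi_*+1$ for large $s$. Then $W^0$ is periodic and
satisfies \eqref{eq:decay} uniformly in $s$. Its residual is
\[
 \mathcal R=D_sW^0+(m,0)+c^0\A W^0=c^0\A W^0-\eta e^{\bar\Phi}\A\bar W .
\]
It is supported in $r_0\le|x|\le2r_0$, and
$|\nabla^j\mathcal R|\le C_je^{-(z+j)s}$. The perturbation
$f=(\varphi,\widetilde V)=W-W^0$ solves
\begin{equation}\label{eq:f}
 D_sf+c\,\A f+(c-c^0)\A W^0=\mathcal N-\mathcal R .
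\end{equation}
The linearized equation, with $\bar c=e^{\bar\Phi}$, is
\begin{equation}\label{eq:linear}
 \partial_sf=\mathcal Lf:=-y\cdot\nabla f-\bar c\,\A f-\bar c\,\varphi\,\A\bar W .
\end{equation}

\subsection{A weighted top-order estimate}

Derivatives are weighted by the sound speed of the profile. This cancels
the leading acoustic commutator, and \eqref{eq:repulsive} then supplies
damping. Let $0\le\vartheta(|y|)\le1$ be a smooth compactly supported cutoff.
Define the radial weight $\w$ by
\[
 \nabla\log\w=\vartheta\nabla\bar\Phi,\qquad \w(0)=1 .
\]
It is a positive constant for large $|y|$. If $|\varphi|\le1$, then
$c|\nabla\Phi^0|\le C\yy^{-z}$. We take $\vartheta=1$ on a ball so large that
\begin{equation}\label{eq:weight}
 (1-\vartheta)c|\nabla\Phi^0|\le\chi_0/2,\qquad
 1-y\cdot\nabla\log\w\ge\chi_0 .
\end{equation}
The second inequality follows from \eqref{eq:repulsive}. With $\nabla^k$
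denoting the full tensor of derivatives of order $k$, put
\[
\begin{gathered}
 F=\nabla^{k-1}\varphi,\qquad H=\nabla^{k-1}\diver\widetilde V,\qquad
 \Omega=\nabla^{k-1}\curl\widetilde V,\\
 \mathcal E_k=\int\w^{2k}\bigl(|\nabla F|^2+|H|^2+|\Omega|^2\bigr).
\end{gathered}
\]
For fixed $k$, $\mathcal E_k\asymp\|\nabla^kf\|_{L^2}^2$ uniformly in $s$.

\begin{lemma}[Top-order damping]\label{lem:top}
There is $k_0\ge4$ such that every $k\ge k_0$ admits positive constants
$\varepsilon_k,R_k,s_k,C_k$ with the following property. If $f$ is a smooth
solution of \eqref{eq:f}, $s\ge s_k$, and
$\|f\|_{L^\infty}+\|\nabla^kf\|_{L^2}\le\varepsilon_k$, then
\begin{equation}\label{eq:top}
 \mathcal E_k'+2\mathcal E_k\le C_k\|f\|_{L^2(B_{R_k})}^2+C_ke^{-s}.
\end{equation}
Compactly supported solutions of \eqref{eq:linear} on $\R^2$ satisfy
\eqref{eq:top} without the last term.
\end{lemma}
\begin{proof}
In this proof, constants without a subscript are independent of $k$.

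\emph{Products and lower derivatives.}
The Gagliardo--Nirenberg inequalities
\begin{equation}\label{eq:GNk}
 \|\nabla^if\|_{L^q}\le C_k\|f\|_{L^\infty}^{1-\theta}\|\nabla^kf\|_{L^2}^\theta,
 \qquad \theta=\frac{i-2/q}{k-1},\qquad
 \frac{i-1}{2(k-1)}\le\frac1q\le\frac i{2k},
\end{equation}
hold for $1\le i\le k$. They are scale invariant, and so uniform in $s$. In
particular we may assume $\|\nabla f\|_{L^\infty}\le1$. The same norms of
$\nabla^iW^0$ are bounded by \eqref{eq:decay}. Suppose that
$i_1+\dots+i_L=k+1$ with $L\ge2$ and all $i_l\ge1$. Then admissible exponents
can be chosen with $\sum1/q_l=1/2$. Hence
\begin{equation}\label{eq:products}
 \Bigl\|\prod_l|\nabla^{i_l}f|\Bigr\|_{L^2}\le C_k\varepsilon_k\|\nabla^kf\|_{L^2},\qquad
 \Bigl\|\prod_l|\nabla^{i_l}W|\Bigr\|_{L^2}\le C_k .
\end{equation}
Let $\Lambda=\sum_{i<k}\|\yy^{i-k-1}\nabla^if\|_{L^2}$. Hardy's inequality
along rays, applied repeatedly, gives
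\[
 \sum_{i<k}\|\yy^{i-k-1/2}\nabla^if\|_{L^2}
 \le C_k\bigl(\|\nabla^kf\|_{L^2}+\|f\|_{L^2(B_1)}\bigr).
\]
Use this outside a large ball and interpolate inside it. For each
$\varepsilon>0$ we obtain $R$ such that
\begin{equation}\label{eq:hardy}
 \Lambda\le\varepsilon\|\nabla^kf\|_{L^2}+C_{k,\varepsilon}\|f\|_{L^2(B_R)} .
\end{equation}

\emph{The differentiated equation.}
Let $\mathbf n=c\nabla\Phi^0$ and
$\partial^\alpha=\partial_{\alpha_1}\cdots\partial_{\alpha_k}$. Then
\begin{equation}\label{eq:diff}
\begin{aligned}
 &(D_s+k)\partial^\alpha f+c\,\A\partial^\alpha f
 +\sum_{l=1}^k\mathbf n_{\alpha_l}\A\partial^{\alpha\setminus\alpha_l}f
 +c\,\partial^\alpha\varphi\,\A W^0\\
 &\qquad=\mathcal G_\alpha+\partial^\alpha(\mathcal N-\mathcal R).
\end{aligned}
\end{equation}
By the chain rule, $|\mathcal G_\alpha|$ is bounded by a sum of terms
$C_k\yy^{j-k-1}\prod_{l=1}^L|\nabla^{i_l}f|$ with $j=\sum i_l\le k+1$. Either
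$L=1$ and $j<k$, or $L\ge2$ and all $i_l\ge1$. The terms with $L=1$ are
controlled by $\Lambda$, and those with $j=k+1$ by \eqref{eq:products}. For
the others, divide the square into a central square of size comparable to
one and dyadic square annuli. On a piece $Q$ of size $\ell$, Moser's
inequality bounds the product in $L^2(Q)$ by
$C_k\varepsilon_k(\|\nabla^jf\|_{L^2(Q)}+\ell^{-j}\|f\|_{L^2(Q)})$. Therefore
\begin{equation}\label{eq:Gbound}
 \|\mathcal G_\alpha\|_{L^2}\le C_k(\varepsilon_k\|\nabla^kf\|_{L^2}+\Lambda).
\end{equation}

\emph{The inviscid terms.}
We have $\frac d{ds}\int h=\int(D_sh+2h)$ for any smooth periodic $h$. By
\eqref{eq:weight}, the operator $D_s+k$ contributes at most
$(1-k\chi_0)\mathcal E_k$ to $\frac12\mathcal E_k'$. The velocity component of
$c\A f+(c-c^0)\A W^0$ is $\nabla(c-c^0)$, so it does not enter the equation
for $\Omega$. In the equations for $\nabla F$ and $H$, the term
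$c\,\partial^\alpha\varphi\,\A W^0$ contributes at most $C\mathcal E_k$. The
two remaining terms on the left of \eqref{eq:diff} contribute $-I$, where
\[
 I=\int\w^{2k}\Bigl[c\diver(H\cdot\nabla F)+(k+1)H\cdot(\mathbf n\cdot\nabla)F
 +(k-1)(\mathbf n\cdot\nabla)H_1\cdot\Delta F_1\Bigr].
\]
Here $H_1=\nabla^{k-2}\diver\widetilde V$ and $F_1=\nabla^{k-2}\varphi$, and
$H\cdot\nabla F$ is the vector with components $H\cdot\partial_iF$. For
$\mathfrak a=\w^{2k}\mathbf n$, integration by parts gives
\[
 \int\mathfrak a_i\bigl(\partial_iH_1\cdot\Delta F_1
       -\partial_jH_1\cdot\partial_i\partial_jF_1\bigr)
 =\int H_1\cdot\bigl(\partial_j\mathfrak a_i\,\partial_i\partial_jF_1
       -\diver\mathfrak a\,\Delta F_1\bigr).
\]
Since $|\nabla\mathfrak a|\le C_k\yy^{-2}$, this is at most
$C_k\Lambda\|\nabla^kf\|_{L^2}$ in absolute value. Up to such an error,
\[
\begin{aligned}
 I&=\int\w^{2k}(H\cdot\nabla F)\cdot\bigl(2k\mathbf n-2kc\nabla\log\w-\nabla c\bigr)\\
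  &=\int\w^{2k}(H\cdot\nabla F)\cdot\bigl(2k(1-\vartheta)\mathbf n-\nabla c\bigr).
\end{aligned}
\]
By \eqref{eq:weight}, the last integral is at most
$(k\chi_0/2+C)\mathcal E_k$ in absolute value.

\emph{Convection and viscosity.}
Let $\mathcal B$ denote any quantity with $\|\mathcal B\|_{L^2}\le C_k$. By
\eqref{eq:products},
\[
 \nabla^k(V\cdot\nabla W+r\A W)=(V\cdot\nabla+r\A)\nabla^kf+\mathcal B .
\]
After one integration by parts, the first part of $\mathcal N$ thus
contributes at most $C_ke^{-ms}$. So does $\mathcal R$. Apart from the
factor $e^{(1-m)s}$, the viscous terms in the equations for $H$ and $\Omega$
are, respectively,
\[
\begin{aligned}
 &\nabla^{k-1}\bigl[\diver(v\nabla(\nu\diver V))+\mu\nabla v\cdot\nabla^\perp\curl V\bigr]\\
 &\qquad=\diver(v\nu\nabla H+\nu\mathcal B)+O(|\nabla\Omega|)+\mathcal B,\\
 &\nabla^{k-1}\bigl[\mu\diver(v\nabla\curl V)+\nabla^\perp v\cdot\nabla(\nu\diver V)\bigr]\\
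 &\qquad=\diver(\mu v\nabla\Omega+\mathcal B)+O(\nu|\nabla H|)+\nu\mathcal B .
\end{aligned}
\]
We used \eqref{eq:products} and $|\partial_\phi^j\nu|\le C_j\nu$. Multiply by
$\w^{2k}H$ and $\w^{2k}\Omega$ and integrate by parts. Since $\nu\ge\mu$, the
dissipation $\int\w^{2k}v(\nu|\nabla H|^2+\mu|\nabla\Omega|^2)$ absorbs every
occurrence of $\nabla H$ and $\nabla\Omega$, with remainder $C_k\sup\nu$. By
\eqref{eq:smallvisc}, the viscous contribution is at most $C_ke^{-s}$.

Collecting the estimates, we find
\[
 \tfrac12\mathcal E_k'\le\bigl(C-\tfrac12k\chi_0\bigr)\mathcal E_k
 +C_k\bigl(\varepsilon_k\|\nabla^kf\|_{L^2}+\Lambda\bigr)\|\nabla^kf\|_{L^2}+C_ke^{-s}.
\]
Choose $k_0$ with $k_0\chi_0/2\ge C+2$. Then take $\varepsilon_k$ small and
apply \eqref{eq:hardy}. This proves \eqref{eq:top}. For \eqref{eq:linear},
the calculation is the same with $c=\bar c$ and $W^0=\bar W$, and without
$\mathcal N$, $\mathcal R$, and the terms with $L\ge2$.
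\end{proof}

\subsection{The linearized flow in a ball}

Fix $k=k_0+2$. Choose a ball $B=B_R$ with $R\ge R_k$ and $\bar c<R$ on
$\partial B$. Put $\mathcal X=H^{k-2}(B)$.

\begin{lemma}[Finitely many unstable modes]\label{lem:split}
Equation \eqref{eq:linear}, without boundary conditions, defines a strongly
continuous semigroup $e^{s\mathcal L}$ on $\mathcal X$. There are
$\delta\in(0,1/2)$, $\delta'>0$, and an invariant splitting
$\mathcal X=\mathcal X_{\rm u}\oplus\mathcal X_{\rm s}$ with
$\dim\mathcal X_{\rm u}<\infty$, such that
\[
 \|e^{s\mathcal L}|_{\mathcal X_{\rm s}}\|\le Ce^{-\delta s},\qquad
 \langle\mathcal L\zeta,\zeta\rangle\ge(\delta'-\delta)|\zeta|^2
 \quad(\zeta\in\mathcal X_{\rm u})
\]
for a suitable scalar product on $\mathcal X_{\rm u}$.
\end{lemma}
\begin{proof}
Extend $f_0\in\mathcal X$ to a function on $\R^2$ with fixed compact support,
by an operator bounded on $L^2$ and $H^{k-2}$. Solve the symmetric hyperbolic
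system \eqref{eq:linear} and restrict the solution to $B$. In the $L^2(B)$
energy identity, the outward boundary flux is at least
$(R-\bar c)|f|^2\ge0$. Solutions in $B$ are therefore determined by their
data and sources in $B$. This gives the semigroup and Duhamel's formula.
Lemma~\ref{lem:top} at order $k-2$ and the $L^2$ estimate yield
\[
 \|e^{s\mathcal L}f_0\|_{\mathcal X}\le Ce^{-s}\|f_0\|_{\mathcal X}+Ce^{Cs}\|f_0\|_{L^2(B)} .
\]
The embedding $\mathcal X\subset L^2(B)$ is compact. So the image of the unit
ball under $e^{s\mathcal L}$ is covered by finitely many balls of radius
$Ce^{-s}$. By Nussbaum's formula \cite{Nussbaum}, the essential spectral
radius of $e^{\mathcal L}$ is at most $e^{-1}$. Its spectrum outside the disc
of radius $e^{-1/2}$ thus consists of finitely many eigenvalues of finite
multiplicity. Choose $\delta\in(0,1/2)$ so that none has modulus
$e^{-\delta}$, and split the spectrum along that circle. On
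$\mathcal X_{\rm u}$ the eigenvalues of $\mathcal L$ have real part greater
than $-\delta$, and the Jordan form gives the scalar product.
\end{proof}

\subsection{Selection of the initial data}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Let $\Pi$ be the projection onto $\mathcal X_{\rm u}$. Restrictions of
$C_c^\infty(\R^2)$ functions are dense in $\mathcal X$. Hence there is a
linear map $J:\mathcal X_{\rm u}\to C_c^\infty(\R^2)$ with
$\Pi(J\zeta|_B)=\zeta$. For $|\zeta_0|\le e^{-\delta s_0}$, take
\[
 f(s_0)=J\zeta_0 .
\]
For large $s_0$ this defines data satisfying \eqref{eq:data}. Let $f$ be the
corresponding solution and put $\zeta(s)=\Pi(f(s)|_B)$. The constants below
do not depend on $s_0$ or $\zeta_0$.

\emph{Bounds before the exit time.}
We claim that, as long as $|\zeta(s)|\le e^{-\delta s}$,
\begin{equation}\label{eq:boot}
 \|f\|_{L^2(B)}+\|\nabla^kf\|_{L^2}\le e^{-2\delta s/3},\qquad
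 \|f\|_{L^\infty}\le\varepsilon_k/2 .
\end{equation}
These bounds hold strictly at $s_0$, so it suffices to improve them. In $B$
we have $W^0=\bar W$ and $\partial_sf=\mathcal Lf+\mathcal Q$, where
\[
 \mathcal Q=\mathcal N-\bar c(e^\varphi-1)\A f-\bar c(e^\varphi-1-\varphi)\A\bar W .
\]
By \eqref{eq:smallvisc} and \eqref{eq:boot},
\begin{equation}\label{eq:Q}
 \|\mathcal Q\|_{\mathcal X}\le Ce^{-s}+C\|f\|_{H^k(B)}^2\le Ce^{-4\delta s/3}.
\end{equation}
Duhamel's formula on $\mathcal X_{\rm s}$ and the assumption on $\zeta$ give
$\|f\|_{\mathcal X}\le Ce^{-\delta s}$. Lemma~\ref{lem:top} and
\eqref{eq:GNk} then give
\begin{equation}\label{eq:improved}
 \|\nabla^kf\|_{L^2}\le Ce^{-\delta s},\qquad
 \|\nabla f\|_{L^\infty}\le Ce^{-\delta s/(k-1)} .
\end{equation}
Interpolation also bounds $\nabla^2f$ pointwise, so \eqref{eq:f} implies
\[
 |D_sf|\le Ce^{-\delta s/(k-1)}+C\mathbf 1_{\{|y|>R\}}\yy^{-z}|f| .
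\]
At fixed $x$ we have $y=e^sx$, and the coefficient of $|f|$ has a uniformly
bounded integral in $s$. Hence
$\|f\|_{L^\infty}\le Ce^{-\delta s_0/(k-1)}$. For large $s_0$ this improves
\eqref{eq:boot} and proves the claim. In particular $\phi\ge\phi_*$, and the
smooth solution cannot cease to exist at a finite $s$ while
$|\zeta|\le e^{-\delta s}$.

\emph{The topological argument.}
At a first time when $|\zeta|=e^{-\delta s}$, Lemma~\ref{lem:split} and
\eqref{eq:Q} give
\[
 \frac d{ds}\bigl(e^{2\delta s}|\zeta|^2\bigr)\ge2\delta'-Ce^{-\delta s/3}>0 .
\]
Suppose that every $\zeta_0$ has such a time $s_*$. By this transversality,
$s_*$ is continuous in $\zeta_0$. The map
$e^{\delta s_0}\zeta_0\mapsto e^{\delta s_*}\zeta(s_*)$ is then a continuous
retraction of the closed unit ball of $\mathcal X_{\rm u}$ onto its boundary.
Brouwer's theorem excludes this. Hence, for some $\zeta_0$, the solution
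exists and satisfies \eqref{eq:boot} and \eqref{eq:improved} for all
$s\ge s_0$, that is, for all $t<T$.

For this solution, $u=V^0+\widetilde V$ is bounded, and
\[
 1-\rho\asymp e^{-\phi}\asymp e^{-ms}\yy^m\asymp(e^{-s}+|x|)^m .
\]
By \eqref{eq:profile}, $\diver\bar V(0)=-me^{-\bar\Phi(0)}<0$. Thus
\eqref{eq:improved} gives $-\diver_xu(t,0)\asymp e^s$. Since
$e^{-s}\asymp(T-t)^{1/(m+1)}$, this proves \eqref{eq:rates}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\beta\ge1$, the laws \eqref{eq:laws} satisfy the structural
condition~\ref{ass} with $\gamma=1$, and Theorem~\ref{thm:global} applies. If
$\beta<1$, the unbounded set $\mathcal M$ contains some $m\ge2/(1-\beta)$,
and Theorem~\ref{thm:blowup} gives a solution that is not global.
\end{proof}

\end{document}
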